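# Strong boundaries and Ulam stability of building lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which lattices in thick regular Euclidean buildings are Ulam stable. If the building has no tree factor, exotic buildings included, then every uniform almost representation of a lattice in a tracial von Neumann algebra is close to a representation. In the presence of tree factors, stability in finite dimension is equivalent to the absence of non-trivial quasimorphisms. The proof attaches to an almost representation a curvature on a strong boundary, and uses the Weyl group to show that it vanishes. The same construction shows that Ulam stability of any countable group holds with a linear estimate, which answers a question of Glebsky, Lubotzky, Monod and Rangarajan.

**Contents.** 1. Introduction. 2. Apartments and measures. 3. Almost representations. 4. Curvature and Weyl groups. 5. Stabilities.

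## 1. Introduction

Ulam's question of whether an approximate homomorphism must lie near a true one has been part of rigidity theory since the work of Kazhdan [Kaz82]. Let $\Gamma$ be a countable group and $M$ a von Neumann algebra. A map $\pi:\Gamma\to U(M)$ is an *$\varepsilon$-representation* if
$$\|\pi(\gamma\gamma')-\pi(\gamma)\pi(\gamma')\|\le\varepsilon\qquad\text{for all }\gamma,\gamma'\in\Gamma .$$
Two maps are *$\delta$-close* if they differ by at most $\delta$ at every element. The group is *Ulam stable* if for every $\delta>0$ there is $\varepsilon>0$ such that every $\varepsilon$-representation in any $U(n)$ is $\delta$-close to a representation.

We call $\Gamma$ *tracially Ulam stable* if the same holds for all tracial $M$, that is, all $M$ with a faithful normal tracial state. Some such restriction on $M$ is needed. For $M=B(\ell^2)$, stability holds for amenable groups [Kaz82], fails for groups containing $F_2$ [BOT13], and according to [Ope26] fails for all non-amenable groups.

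Burger, Ozawa and Thom [BOT13] proved that $\mathrm{SL}_n(\mathbf Z)$ is Ulam stable for $n\ge3$, using bounded generation. Glebsky, Lubotzky, Monod and Rangarajan [GLMR23] took up a problem of Monod [Mon06, Problem F] and built an asymptotic version of bounded cohomology. With it they proved Ulam stability for lattices in many higher rank semisimple groups, among them all simple groups of rank at least $2$ over non-archimedean local fields. Their theory also applies to lamplighters and Thompson groups [FR23]. For lattices, the proof induces to the ambient algebraic group and works with its parabolic subgroups.

This leaves open the higher rank lattices that have no ambient algebraic group. Such lattices act on exotic buildings of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, or on products of trees. They can be non-linear [BCL19] and even simple [BM00b, TW25, LW26]. To our knowledge, none of them was known to be Ulam stable. We settle the problem for all lattices in Euclidean buildings. Buildings are always assumed locally finite, thick and regular, and lattices need not be uniform.

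**Theorem 1.** *For every $d$ there is $\varepsilon_d>0$ with the following property. Let $\Gamma$ be a lattice in a $d$-dimensional Euclidean building with no tree factor, and let $M$ be a tracial von Neumann algebra. If $\varepsilon\le\varepsilon_d$, then every $\varepsilon$-representation $\Gamma\to U(M)$ is $56\varepsilon$-close to a representation.*

For Bruhat–Tits buildings this goes beyond [GLMR23] as well, since $M$ may be a $\mathrm{II}_1$ factor and the constants do not depend on the lattice or the field. Tree factors separate the two notions of stability.

**Theorem 2.** *Let $\Gamma$ be a type-preserving lattice in a Euclidean building $X$. Then $\Gamma$ is tracially Ulam stable if and only if $X$ has no tree factor. Moreover, the following are equivalent.*

- *(a) $\Gamma$ is Ulam stable.*
- *(b) Every homogeneous quasimorphism $\Gamma\to\mathbf R$ is a homomorphism.*
- *(c) For every tree factor $T$ of $X$, the closure of the image of $\Gamma$ in $\mathrm{Aut}(T)$ is $2$-transitive on $\partial T$.*

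*When they hold, the estimate of Theorem 1 holds for all finite-dimensional $M$.*

The simple groups of Burger and Mozes satisfy (c). By Malcev's theorem, an infinite finitely generated simple group has no non-trivial finite-dimensional representation. This gives the following.

**Corollary 3.** *Let $\Gamma$ be one of the simple lattices of [BM00b], or one of the simple $\tilde C_2$-lattices of [TW25]. If $\varepsilon\le\varepsilon_2$, then every $\varepsilon$-representation $\pi:\Gamma\to U(n)$ satisfies $\|\pi(\gamma)-1\|\le56\varepsilon$ for all $\gamma$.*

The first half of the proof applies to every countable group. The authors of [GLMR23] allow any submultiplicative unitarily invariant matrix norm, and they raise the question of whether a group can be uniformly stable without a linear estimate. For countable groups and such norms, it cannot.

**Theorem 4.** *Let $\Gamma$ be a countable group. Let $M$ be a tracial von Neumann algebra with its operator norm, or a matrix algebra with a submultiplicative unitarily invariant norm. Let $\pi:\Gamma\to U(M)$ be an $\varepsilon$-representation with $\varepsilon\le1/100$. Suppose that the restriction of $\pi$ to some finite index subgroup is $1/10$-close to a representation in operator norm. Then $\pi$ is $56\varepsilon$-close to a representation.*

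In particular, Ulam stability implies linear stability for all submultiplicative unitarily invariant norms, and it passes to finite index overgroups.

Our approach comes from the work of Derimay [Der25] on cocycles with hyperbolic-like targets. He shows that the space $\Omega$ of chambers at infinity is a strong boundary of $\Gamma$ in the sense of Bader and Furman [BF14], and that the spherical Weyl group acts on $\Omega^2$. He then uses the prouniform measures of [BFL23] to pass from generic pairs of chambers to adjacent ones, and to come back along galleries. We apply this scheme to a connection, in three steps.

1. Amenability turns $\pi$ into a true cocycle over $\Omega$. The Weyl group provides a parallel transport between the chambers of almost every apartment.
2. The transport between adjacent chambers does not depend on the apartment. The obstruction to stability is then the holonomy around three chambers sharing a panel.
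3. If this holonomy has size $\eta$, the geometry of the building forces $\eta\le K\varepsilon\eta$. So it vanishes.

Several other ideas are borrowed. The averaging in Section 3 is that of Kazhdan and Shtern (see [BOT13]), performed over an amenable action. Amenable actions and corrections to exact cocycles also appear in [GLMR23]. Our curvature is a non-commutative form of the Burger–Monod description of $H^2_b$ on a boundary [BMo02], and the reduction to panels is modelled on [MS04]. Wall trees and Hopf arguments in exotic buildings are central to [BCL19, LW26]. The reduction to aligned triples in a tree follows [BuM19].

**Organisation of the paper.** Section 2 describes the measure on the space of apartments and shows that generic apartments are joined by short chains. Section 3 corrects almost representations over amenable actions. Section 4 defines the curvature, proves Theorem 4, and shows that the curvature vanishes for building lattices. Theorems 1 and 2 are deduced in Section 5.

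## 2. Apartments and measures

### 2.1. Euclidean buildings

We refer to [AB08, Wei09, Rou23] for this subsection and the next.

Let $X$ be a finite product of irreducible Euclidean buildings, with its complete system of apartments. Its model apartment $\Sigma$ is a Euclidean vector space of dimension $d$, cut into alcoves by walls. The affine Weyl group is $W_{\rm aff}=Q\rtimes W$, where $Q$ consists of translations and $W$ fixes $0$.

A *marked apartment* is a type-preserving isometric embedding $\varphi:\Sigma\to X$. Marked apartments form a locally compact space $\mathscr F$, on which $W_{\rm aff}$ acts by precomposition. By regularity, each wall $H$ has a parameter $q_H\ge2$, invariant under $W_{\rm aff}$, such that each facet of $\varphi(H)$ lies in $q_H+1$ alcoves.

A *lattice* is a subgroup $\Gamma<\mathrm{Aut}(X)$ with finite stabilizers such that $\sum_C1/|\Gamma_C|<\infty$, where $C$ runs over representatives of the orbits of alcoves. Its type-preserving subgroup has finite index. Lattices are assumed type-preserving until Section 5.

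### 2.2. Chambers, panels and trees at infinity

The walls through $0$ cut $\Sigma$ into closed cones, the *Weyl chambers*. We fix one of them, $\Lambda_0$. Their codimension one faces are called *panels* and denoted by $\mathfrak p$.

Let $\Omega$ be the set of chambers of the building at infinity. We write $\varphi(\Lambda)\in\Omega$ and $\varphi(\mathfrak p)$ for the chamber and the panel at infinity defined by $\varphi\in\mathscr F$. We use three standard facts.

**(B1)** Two opposite chambers lie in a unique apartment $A(\omega,\omega')$. The map $\varphi\mapsto(\varphi(\Lambda_0),\varphi(-\Lambda_0))$ identifies $\mathscr F/Q$ with the set of opposite pairs. Thus $W$ acts on this set, and its longest element acts as the flip.

**(B2)** Let $\Lambda,\Lambda'$ be equal or adjacent, and let $R=\Lambda\cup\Lambda'$. If $\varphi(\Lambda)=\psi(\Lambda)$ and $\varphi(\Lambda')=\psi(\Lambda')$, then for some $t\in Q$ the maps $\varphi t$ and $\psi$ agree on a $Q$-translate of $R$.

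Indeed, the intersection of the two apartments is closed and convex, and contains sectors in both directions. On it the markings differ by an element of $W_{\rm aff}$ whose linear part fixes $\Lambda$.

**(B3)** Each panel $p$ at infinity has a *panel tree* $T_p$, whose ends are the chambers containing $p$. Its vertices are the classes of cones $\varphi(a+\mathfrak p)$, where $\varphi(\mathfrak p)=p$ and $a+\mathfrak p$ lies in a wall. Two such cones are equivalent if their intersection contains a third.

Let $(H_k)_{k\in\mathbf Z}$ be a parallel class of walls, in their natural order, and let $\varphi\in\mathscr F$. The union of the apartments containing a wall parallel to $\varphi(H_0)$ splits as $T\times H_0$, where the *wall tree* $T$ is thick and semi-regular. These apartments are the sets
$$A[x,y]=(x,y)\times H_0,\qquad x\ne y\in\partial T .$$
The walls $\varphi(H_k)$ form a line $(v_k(\varphi))_k$ in $T$. For every panel $\mathfrak p$ parallel to $H_0$, the natural map $T\to T_{\varphi(\mathfrak p)}$ is an isomorphism.

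For a vertex $v$ of such a tree, let $\lambda_v$ be the law of the end of a uniform non-backtracking ray from $v$. These measures are equivalent, and "almost every end" refers to their class. Since $\lambda_v$ is also the hitting law of the simple random walk, martingale convergence gives
$$\|F\|_\infty=\sup_v\Big|\int F\,d\lambda_v\Big|\qquad\text{for }F\in L^\infty(\partial T),\tag{2.1}$$
even if $v$ is restricted to the vertices of one parity.

### 2.3. The prouniform measure

We recall the construction of [BFL23] and [Der25, §§2.3–2.4], in the form we need.

By a *convex set* we mean a convex union of closed alcoves. A wall *cuts* it if it meets its interior. Let $Y$ be a bounded convex set, and let $D\not\subset Y$ be an alcove adjacent to an alcove $C\subset Y$ across a wall $H$. Then $Y$ lies on one side of $H$, and $H$ is the only new wall that cuts the smallest convex set $Y'\supset Y\cup D$.

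An embedding of $Y$ has exactly $q_H$ extensions to $Y'$. Indeed, sending $D$ to any of the $q_H$ appropriate neighbours of the image of $C$ preserves Weyl distances. The resulting map extends to $\Sigma$ [AB08, Theorem 5.73]. Its extension to $Y'$ is unique, because a minimal gallery is determined by its type and its endpoints.

Consequently there is a measure $\mu$ on $\mathscr F$ such that, for every embedding $\psi$ of a bounded convex set $Y$,
$$\mu\{\varphi:\varphi|_Y=\psi\}=\prod_{H\text{ cuts }Y}q_H^{-1}.$$
It is invariant under $\Gamma\times W_{\rm aff}$, and has the following properties.

**(M1)** For a $\Gamma$-invariant $F\ge0$, set $\int_{\Gamma\backslash\mathscr F}F=\int F\chi\,d\mu$, where $\chi\ge0$ and $\sum_\gamma\chi(\gamma\varphi)=1$. This does not depend on $\chi$, so it is $W_{\rm aff}$-invariant. One may take $\chi$ to depend only on the image of any given alcove. The total mass is $\sum_C1/|\Gamma_C|<\infty$.

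**(M2)** Let $\nu$ be a harmonic measure on $\Omega$. Under (B1), the class of $\mu$ corresponds to the class of $\nu\otimes\nu$.

Indeed, the harmonic measure $\nu_o$ is the law of a uniform sector based at $o$, and its class does not depend on $o$. Given $\varphi(0)=o$, the pair in (B1) has law $\nu_o\otimes\nu_o$ conditioned on the two sectors having opposite germs at $o$. As $o$ varies these events cover the opposite pairs, which form a conull set [RT21].

**(M3)** Let $\mathfrak h$ be a half-apartment of $\Sigma$. The extensions of $\varphi|_{\mathfrak h}$ to $\Sigma$ correspond to the ways of prolonging a ray of the wall tree to a line. The conditional law $\mu^\varphi_{\mathfrak h}$ of $\mu$ given $\varphi|_{\mathfrak h}$ is that of a uniform non-backtracking prolongation.

Indeed, fix an alcove $D\not\subset\mathfrak h$ and exhaust $\mathfrak h$ by bounded convex sets $Y$. Eventually the walls separating $D$ from $Y$ are exactly those separating $D$ from $\mathfrak h$, and the formula for $\mu$ applies.

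### 2.4. Chains of generic apartments

**Definition 2.1.** A Borel set $\mathscr G\subset\mathscr F$ is *saturated* if it is conull and $\Gamma\times W_{\rm aff}$-invariant, and if $\mu^\varphi_{\mathfrak h}(\mathscr G)=1$ for all $\varphi\in\mathscr G$ and all $\mathfrak h$.

Every conull set contains a saturated one. To see this, start from an invariant conull Borel subset $\mathscr G_0$, put
$$\mathscr G_{n+1}=\{\varphi\in\mathscr G_n:\mu_{\mathfrak h}^\varphi(\mathscr G_n)=1\text{ for all }\mathfrak h\},$$
and take the intersection.

We also regard a saturated set as a set of unmarked apartments. By (M3), if $A[x,y]\in\mathscr G$ then $A[x,z]\in\mathscr G$ for almost every $z$. Applying this twice, $A[z,z']\in\mathscr G$ for almost every $(z,z')$.

Two marked apartments differ by a *move along $H$* if they agree on a half-apartment bounded by the wall $H$.

**Lemma 2.2.** *There is $N$, depending only on $d$, with the following property. If $\mathscr G$ is saturated, then almost every pair $(\varphi,\psi)$ is joined by a chain of at most $N$ moves inside $\mathscr G$. If the wall $H_0$ comes from an irreducible factor of dimension at least $2$, the chain can be chosen with no move along a wall parallel to $H_0$.*

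*Proof.* Let $\varphi\in\mathscr G$ and let $r$ be the reflection in a wall $H$. Write $\varphi(\Sigma)=A[x,y]$ in the wall tree of $\varphi(H)$. By thickness, the ends $z$ that branch off the line $(x,y)$ at the vertex $\varphi(H)$ form a set of positive measure. Choose one with $A[x,z],A[y,z]\in\mathscr G$. The oriented lines
$$(x,y),\quad(x,z),\quad(y,z),\quad(y,x)$$
give three moves along $H$ from $\varphi$ to $\varphi r$.

Every element of $W_{\rm aff}$ is a product of boundedly many reflections, since $Q$ has a basis of coroots and each multiple of a coroot is a product of two reflections. So any two markings of an apartment of $\mathscr G$ are joined by a bounded chain.

By (M2), it remains to join $A(\alpha,\omega)$ to $A(\alpha',\omega')$ for almost every quadruple of chambers. Let $\omega=\omega_0,\dots,\omega_m=\omega'$ be the minimal gallery of some fixed type. By (M2) and $W$-invariance, the law of each $\omega_i$ is equivalent to $\nu$, and $\omega_i$ is independent of $\alpha$. So almost surely all the $A(\alpha,\omega_i)$ exist and lie in $\mathscr G$. Two consecutive ones share a half-apartment, whose boundary wall contains the panel $\omega_i\cap\omega_{i+1}$ at infinity. This joins $A(\alpha,\omega)$ to $A(\alpha,\omega')$. The same argument joins the latter to $A(\alpha',\omega')$.

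For the last assertion, choose a reflection $r$ whose wall is neither parallel nor orthogonal to $H_0$. Suppose that $\varphi,\psi\in\mathscr G$ differ by a move along a wall $H$ parallel to $H_0$. Then $\varphi r$ and $\psi r$ differ by a move along $rH$, which is not parallel to $H_0$. Passing through $\varphi r$ and $\psi r$ replaces the forbidden move by seven allowed ones. ∎

## 3. Almost representations

### 3.1. Norms and expectations

From now on $(M,\|\cdot\|)$ is as in Theorem 4, with trace $\tau$. In both cases the balls of $\|\cdot\|$ are weak-$*$ closed, and
$$\|a\|_{\rm op}\le\|a\|=\|a^*\|,\qquad\|bab'\|\le\|b\|_{\rm op}\|a\|\,\|b'\|_{\rm op}.$$
We may replace $M$ by the algebra generated by the countably many given unitaries. So we assume that $L^2(M,\tau)$ is separable, and measurability refers to this space. Identities and bounds for measurable functions are meant almost everywhere.

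Let a countable group $G$ act on a standard probability space $Y$, preserving the measure class. A *cocycle* is a measurable map $c:G\times Y\to U(M)$ with $c(gg',y)=c(g,g'y)c(g',y)$.

The action is *amenable* if and only if there is a $G$-equivariant conditional expectation $L^\infty(G\times Y)\to L^\infty(Y)$ [Zim84, AEG94]. Amenability passes to subgroups, to finite index overgroups, and to products with any other such action.

Put $\mathcal N=L^\infty(Y)\,\bar\otimes\,M$, with its $G$-action $\sigma$. Applying the expectation after each normal functional on $M$ gives a map
$$\mathbf E:\ell^\infty(G,\mathcal N)\to\mathcal N .$$
It is a projection of norm one, hence $\mathcal N$-bimodular by Tomiyama's theorem. It is contractive for the supremum of $\|\cdot\|$. It intertwines $\sigma$ with the action $(\tilde\sigma_gF)_k=\sigma_g(F_{g^{-1}k})$.

### 3.2. Correction over an amenable action

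**Lemma 3.1.** *Assume that $G$ acts amenably on $Y$.*

1. *If $\pi:G\to U(M)$ is an $\varepsilon$-representation with $\varepsilon\le1/100$, there is a cocycle $c$ with $\|c(g,y)-\pi(g)\|\le2\varepsilon$.*
2. *If $c,c'$ are cocycles with $\|c-c'\|\le\delta<1$, there is $f:Y\to U(M)$ with $\|f-1\|\le3\delta$ and $c(g,y)=f(gy)c'(g,y)f(y)^{-1}$.*

*Proof.* Writing $c_g(y)=c(g,g^{-1}y)$ turns the cocycle identity into $c_{gg'}=c_g\sigma_g(c_{g'})$.

(1) Let $a=(a_g)$ be a family of unitaries of $\mathcal N$ with defect at most $\delta\le1/100$, meaning that $\|a_{gg'}-a_g\sigma_g(a_{g'})\|\le\delta$. View $a$ as an element of $\ell^\infty(G,\mathcal N)$. Then $\beta_g=a\,\tilde\sigma_g(a)^*$ is an exact cocycle for $\tilde\sigma$, and it is within $\delta$ of the constant $a_g$. Put $b_g=\mathbf E\beta_g$.

If $F,F'$ are within $\delta$ of elements $F_0,F_0'\in\mathcal N$, bimodularity gives
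$$\mathbf E(FF')-\mathbf EF\,\mathbf EF'=\mathbf E\big((F-F_0)(F'-F'_0)\big)-\mathbf E(F-F_0)\,\mathbf E(F'-F'_0),$$
which has norm at most $2\delta^2$. Hence
$$\|b_g-a_g\|\le\delta,\qquad\|b_{gg'}-b_g\sigma_g(b_{g'})\|\le2\delta^2,\qquad\|1-b_g^*b_g\|\le2\delta^2 .$$
The unitary $a'_g=b_g|b_g|^{-1}$ satisfies $\|a'_g-b_g\|=\|1-|b_g|\|\le2\delta^2$. So $a'$ has defect at most $8\delta^2$ and is within $\delta+2\delta^2$ of $a$. Iterate this construction, starting from $a_g=\pi(g)$. The iterates converge to a cocycle within $2\varepsilon$ of $\pi$.

(2) The contraction $b=\mathbf E\big((c_k{c'_k}^*)_k\big)$ satisfies $c_g\sigma_g(b){c'_g}^*=b$ and $\|b-1\|\le\delta$. Its polar part $f$ is unitary and satisfies the same identity. Finally $\|f-b\|\le\|1-b^*b\|\le2\delta$. ∎

## 4. Curvature and Weyl groups

Throughout this section, $\pi:\Gamma\to U(M)$ is an $\varepsilon$-representation with $\varepsilon\le1/100$.

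### 4.1. Connections on a strong boundary

In this subsection $\Gamma$ is any countable group. A *strong boundary* is an amenable $\Gamma$-space $B$ such that every equivariant map from $B^2$ to a separable metric space with an isometric action is essentially constant. Every countable group has one, namely the Poisson boundary of a symmetric generating measure [Kai03, BF14].

**Proposition 4.1.** *Let $B$ be an amenable $\Gamma$-space. Let $W$ be a finite group of measure class preserving automorphisms of $B^2$ commuting with $\Gamma$. There are cocycles $c:\Gamma\times B\to U(M)$ and $\hat c:W\times B^2\to U(M)$ with $\|c-\pi\|\le2\varepsilon$, $\|\hat c-1\|\le27\varepsilon$ and*
$$\hat c(w,\gamma\xi)=c(\gamma,\mathrm{pr}_1w\xi)\,\hat c(w,\xi)\,c(\gamma,\mathrm{pr}_1\xi)^{-1}.$$

*Proof.* Lemma 3.1(1) gives $c$. Apply it again to the amenable action of $\Gamma\times W$ on $B^2$ and to the map $(\gamma,w)\mapsto\pi(\gamma)$. We obtain a cocycle of $\Gamma\times W$. On $W$ it is within $3\varepsilon$ of $1$, because $\|\pi(1)-1\|\le\varepsilon$. On $\Gamma$ it is within $4\varepsilon$ of $c\circ\mathrm{pr}_1$.

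By Lemma 3.1(2), after conjugating by a function within $12\varepsilon$ of $1$, it equals $c\circ\mathrm{pr}_1$ on $\Gamma$. Let $\hat c$ be its restriction to $W$. The formula expresses that $\gamma$ and $w$ commute. ∎

**Definition 4.2.** A *connection for $\pi$* consists of a cocycle $c$ over $B$ and a map $u:B^2\to U(M)$ such that $\|c-\pi\|\le2\varepsilon$, $\|u-1\|\le27\varepsilon$ and
$$u(\omega',\omega)=u(\omega,\omega')^{-1},\qquad u(\gamma\omega,\gamma\omega')=c(\gamma,\omega)\,u(\omega,\omega')\,c(\gamma,\omega')^{-1}.$$
Its *curvature* is $u(\omega,\omega')u(\omega',\omega'')u(\omega'',\omega)$. The connection is *flat* if its curvature equals $1$.

Connections exist. Take any $W$ containing the flip in Proposition 4.1, and put $u(\omega,\omega')=\hat c(\mathrm{flip},(\omega',\omega))$.

**Proposition 4.3.** *Let $(c,u)$ be a connection for $\pi$.*

1. *If it is flat, then $\pi$ is $56\varepsilon$-close to a representation.*
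2. *If $B$ is a strong boundary and $\pi$ is $1/10$-close to a representation $\rho$ in operator norm, then it is flat.*

*Proof.* (1) For a generic $\omega_0$, the function $f=u(\cdot,\omega_0)$ satisfies $u(\omega,\omega')=f(\omega)f(\omega')^{-1}$. The equivariance of $u$ then says that $f(\gamma\omega)^{-1}c(\gamma,\omega)f(\omega)$ does not depend on $\omega$. It is therefore a representation, and it lies within $(27+2+27)\varepsilon$ of $\pi$.

(2) Apply Lemma 3.1(2) for the operator norm. It gives $c(\gamma,\omega)=f(\gamma\omega)\rho(\gamma)f(\omega)^{-1}$ with $\|f-1\|_{\rm op}\le0.36$. The map $f(\omega)^{-1}u(\omega,\omega')f(\omega')$ is equivariant for the isometric action $\mathrm{Ad}\,\rho$ on $L^2(M)$, so it is a constant $z$. Exchanging $\omega$ and $\omega'$ gives $z=z^{-1}$. As $\|z-1\|_{\rm op}<1$, we get $z=1$. Thus $u(\omega,\omega')=f(\omega)f(\omega')^{-1}$, which is flat. ∎

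*Proof of Theorem 4.* Take a connection for $\pi$ on a strong boundary $B$ of $\Gamma$, and let $\Gamma_0$ be the given finite index subgroup.

The space $B$ is also a strong boundary of $\Gamma_0$. Indeed, a $\Gamma_0$-map $F:B^2\to Z$ defines a $\Gamma$-map $\xi\mapsto(F(\gamma\xi))_\gamma$ into the co-induced metric space $Z^{[\Gamma:\Gamma_0]}$, which must be constant.

Proposition 4.3(2), applied to $\Gamma_0$, shows that the connection is flat. Proposition 4.3(1), applied to $\Gamma$, concludes. ∎

### 4.2. From apartments to adjacent chambers

We return to a lattice $\Gamma$ in $X$. The space $(\Omega,\nu)$ is a strong boundary of $\Gamma$ by [Der25]. As we allow reducible buildings, we note that amenability in this generality is given by [Léc10]. The ergodicity we use is reproved in Remark 4.5.

By (B1) and (M2), Proposition 4.1 applies to the spherical Weyl group, acting by $w\cdot\varphi=\varphi w^{-1}$. Put
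$$u_\varphi(w'\Lambda_0,w\Lambda_0)=\hat c(w'^{-1}w,\varphi w).$$
For almost every $\varphi$, these unitaries are within $27\varepsilon$ of $1$ and satisfy
$$\begin{aligned}u_\varphi(\Lambda,\Lambda')\,u_\varphi(\Lambda',\Lambda'')&=u_\varphi(\Lambda,\Lambda''),\\ u_{\varphi w}(\Lambda,\Lambda')&=u_\varphi(w\Lambda,w\Lambda'),\\ u_{\gamma\varphi}(\Lambda,\Lambda')&=c(\gamma,\varphi(\Lambda))\,u_\varphi(\Lambda,\Lambda')\,c(\gamma,\varphi(\Lambda'))^{-1}.\end{aligned}\tag{4.1}$$
Here $w\in W_{\rm aff}$ acts on Weyl chambers through its linear part. The formula $u(\varphi(\Lambda_0),\varphi(-\Lambda_0))=u_\varphi(\Lambda_0,-\Lambda_0)$ defines a connection for $\pi$. Our goal is to prove that it is flat.

Let $\mathcal H(\Lambda,\Lambda')$ be the Hilbert space of maps $F:\mathscr F\to L^2(M)$ such that
$$F(\gamma\varphi)=c(\gamma,\varphi(\Lambda))\,F(\varphi)\,c(\gamma,\varphi(\Lambda'))^{-1},\qquad\int_{\Gamma\backslash\mathscr F}\|F\|_2^2<\infty .$$
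The integrand is $\Gamma$-invariant because $\tau$ is a trace. By (M1), this space contains all bounded equivariant maps, and $Q$ acts on it unitarily by precomposition. The next lemma plays the role of Mautner's lemma.

**Lemma 4.4.** *Let $R$ be a convex set containing translates of $\Lambda$ and $\Lambda'$. Let $t\in Q$ be such that the sets $R-nt$ increase to $\Sigma$. If $\mathcal K\subset\mathcal H(\Lambda,\Lambda')$ is a finite-dimensional $t$-invariant subspace, then every element of $\mathcal K$ is almost everywhere a function of $\varphi|_R$.*

*Proof.* Let $P_n$ be the conditional expectation given $\varphi|_{R-nt}$. This restriction determines $\varphi(\Lambda)$ and $\varphi(\Lambda')$, so $P_n$ preserves equivariance.

Compute the norm using a function $\chi$ as in (M1) that depends only on the image of an alcove of $R$. Then the $P_n$ are orthogonal projections, and they converge strongly to the identity by martingale convergence. As $\mathcal K$ is finite-dimensional, $\|(1-P_n)|_{\mathcal K}\|\to0$.

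On the other hand, $P_n$ is the conjugate of $P_0$ by a power of $t$, which is unitary and preserves $\mathcal K$. So this norm does not depend on $n$, and it is zero. ∎

**Remark 4.5.** The lemma holds for any cocycle $c$, in particular for a representation $\rho$. Apply it to the translates of $\Lambda_0$ and of $-\Lambda_0$, and use (B2). An $\mathrm{Ad}\,\rho$-equivariant map $\Omega^2\to U(M)$ is then a function of either variable alone, hence constant. This is all the ergodicity needed in Proposition 4.3(2).

**Proposition 4.6.** *There is a Borel map $U$ from ordered pairs of adjacent chambers of $\Omega$ to $U(M)$ such that, for almost every $\varphi$ and all adjacent $\Lambda,\Lambda'$,*
$$u_\varphi(\Lambda,\Lambda')=U(\varphi(\Lambda),\varphi(\Lambda')).$$

*Proof.* By (4.1), it suffices to treat the pair $(\Lambda_0,s\Lambda_0)$ for each simple reflection $s$. The map $F(\varphi)=u_\varphi(\Lambda_0,s\Lambda_0)$ is a $Q$-invariant vector of $\mathcal H(\Lambda_0,s\Lambda_0)$.

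Apply Lemma 4.4 to each $Q$-translate of $R=\Lambda_0\cup s\Lambda_0$, with $t$ in the interior of $\Lambda_0$. We obtain a $Q$-invariant conull Borel set on which $F(\varphi)=F(\psi)$ whenever $\varphi$ and $\psi$ agree on such a translate. By (B2), on this set $F$ is constant along the fibres of $\varphi\mapsto(\varphi(\Lambda_0),\varphi(s\Lambda_0))$. It therefore factors through a Borel map, by Lusin's separation theorem. ∎

We fix a saturated set $\mathscr G$ on which the bound $27\varepsilon$, the identities (4.1) and Proposition 4.6 all hold. We shrink it whenever a further almost sure property is needed.

### 4.3. The curvature of a panel

Until the end of Section 4 we make the following assumption.

**(H)** *Either $X$ has no tree factor, or $M$ is finite-dimensional and condition (c) of Theorem 2 holds.*

This forces $d\ge2$, since a discrete subgroup of $\mathrm{Aut}(T)$ is closed and countable.

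For three chambers $x,y,z$ containing a panel $p$, put
$$h(x,y,z)=U(x,y)U(y,z)U(z,x),\qquad\theta=h-1 .$$
Let $\eta$ be the least number such that $\|\theta(x,y,z)\|_{\rm op}\le\eta$ for almost every $\varphi$, every panel $p=\varphi(\mathfrak p)$, and almost every triple of ends of $T_p$. By saturation, $\eta\le81\varepsilon$.

We write $a\approx b$ if $\|a-b\|_{\rm op}\le K\varepsilon\eta$ for a constant $K$ depending only on $d$. Thus a product of two values of $\theta$ is $\approx0$. Likewise $a\theta a^{-1}\approx\theta$ for any unitary $a$ within $27\varepsilon$ of $1$.

For vertices $v,v',v''$ of $T_p$, set
$$\Theta_p(v,v',v'')=\iiint\theta(x,y,z)\,d\lambda_v(x)\,d\lambda_{v'}(y)\,d\lambda_{v''}(z).$$
Fix a parallel class of walls $(H_k)$. For $i,j,k\in\mathbf Z$ and a panel $\mathfrak p$ parallel to $H_0$, set
$$F^{ijk}_{\mathfrak p}(\varphi)=\Theta_{\varphi(\mathfrak p)}\big(v_i(\varphi),v_j(\varphi),v_k(\varphi)\big).$$

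**Lemma 4.7.** *Let $\varphi\in\mathscr G$, let $\mathfrak p,\mathfrak p'$ be parallel to $H_0$, and let $p=\varphi(\mathfrak p)$. For all vertices $v,v',v'',m$ of $T_p$ and all $i,j,k$:*

1. $\Theta_p(v',v,v'')\approx-\Theta_p(v,v',v'')$;
2. $\Theta_p(v,v',v'')\approx\Theta_p(v,v',m)+\Theta_p(v',v'',m)-\Theta_p(v,v'',m)$;
3. $F^{ijk}_{\mathfrak p}(\varphi)\approx F^{ijk}_{\mathfrak p'}(\varphi)$.

*Proof.* Almost every pair of ends spans an apartment of $\mathscr G$. For such a pair, $U(y,x)=U(x,y)^{-1}$ is within $27\varepsilon$ of $1$. So almost everywhere
$$h(y,x,z)=U(y,x)\,h(x,y,z)^{-1}\,U(x,y),$$
$$h(x,y,z)\,h(x,z,z')=U(x,y)\,h(y,z,z')\,U(y,x)\,h(x,y,z').$$
These identities give
$$\theta(y,x,z)\approx-\theta(x,y,z),\qquad\theta(x,y,z)+\theta(x,z,z')\approx\theta(y,z,z')+\theta(x,y,z').$$
Integrating proves (1) and (2).

For (3), let $T$ be the wall tree. An end $x$ of $T$ determines a half-apartment at infinity, which contains a chamber $x_p$ at $p$ and a chamber $x_{p'}$ at $p'=\varphi(\mathfrak p')$. Let $a(x)$ be the product of the values of $U$ along a minimal gallery of fixed type from $x_p$ to $x_{p'}$.

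This gallery lies in every apartment $A[x,y]$. If $A[x,y]\in\mathscr G$, the first identity in (4.1) gives $\|a(x)-1\|\le27\varepsilon$ and
$$U(x_p,y_p)\,a(y)=a(x)\,U(x_{p'},y_{p'}).$$
Hence, for almost every triple,
$$\theta(x_p,y_p,z_p)=a(x)\,\theta(x_{p'},y_{p'},z_{p'})\,a(x)^{-1}\approx\theta(x_{p'},y_{p'},z_{p'}).$$
The isomorphisms $T_p\simeq T\simeq T_{p'}$ preserve the measures $\lambda_v$, so (3) follows by integration. ∎

The next lemma is needed only for tree factors.

**Lemma 4.8.** *Suppose that $X=T\times X'$, where $T$ is a tree satisfying (c). Let $Q'<Q$ be the translation group of $X'$. Then $\Gamma\times Q'$ acts ergodically on $\mathscr F$.*

*Proof.* Write $\Sigma=\Sigma_T\times\Sigma'$ and $\varphi=(\varphi_T,\varphi')$, and let $F$ be a bounded invariant function. Let $\Lambda'$ be a Weyl chamber of $\Sigma'$.

Apply Lemma 4.4, with the trivial cocycle and $t\in Q'$, to the translates of $\Sigma_T\times\Lambda'$. By (B2), $F$ is a function of $(\varphi_T,\varphi'(\Lambda'))$. In the same way it is a function of $(\varphi_T,\varphi'(-\Lambda'))$. By (M2) for $X'$, it depends only on $\varphi_T$.

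In a closed subgroup of $\mathrm{Aut}(T)$ that is $2$-transitive on $\partial T$, every vertex stabilizer is transitive on all spheres around that vertex [BM00a, Lemma 3.1.1]. So $\Gamma$ is transitive on the type-preserving embeddings of any bounded segment of $\Sigma_T$. The conditional expectation of $F$ given such an embedding is therefore constant. By martingale convergence, $F$ is constant. ∎

**Lemma 4.9.** *Fix $\mathfrak p$ parallel to $H_0$. There are elements $f(i,j,k)\in M$, of operator norm at most $2$, such that $F^{ijk}_{\mathfrak p}(\varphi)\approx f(i,j,k)$ for almost every $\varphi$.*

*Proof.* We drop $i,j,k$ from the notation. By Fubini's theorem, it is enough to show that $F_{\mathfrak p}(\varphi)\approx F_{\mathfrak p}(\psi)$ for almost every pair $(\varphi,\psi)$.

Suppose first that $\varphi,\psi\in\mathscr G$ agree on a half-apartment $\mathfrak h$ whose wall is not parallel to $H_0$. Some panel $\mathfrak p'$ parallel to $H_0$ has its interior pointing strictly into $\mathfrak h$. Each $H_l\cap\mathfrak h$ then contains a translate of $\mathfrak p'$. So $\varphi(\mathfrak p')=\psi(\mathfrak p')$, and $v_l(\varphi)=v_l(\psi)$ in the tree of this panel for every $l$. Lemma 4.7(3) gives
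$$F_{\mathfrak p}(\varphi)\approx F_{\mathfrak p'}(\varphi)=F_{\mathfrak p'}(\psi)\approx F_{\mathfrak p}(\psi).$$
If $H_0$ comes from a factor of dimension at least $2$, Lemma 2.2 finishes the proof.

Otherwise $H_0$ comes from a tree factor, $M$ is finite-dimensional, and we must also treat moves along the walls $H_l$. Let $\Lambda^+$ and $\Lambda^-$ be the two Weyl chambers containing $\mathfrak p$. Define $F^\pm(\varphi)$ like $F_{\mathfrak p}(\varphi)$, with the integrand replaced by
$$U(\varphi(\Lambda^\pm),x)\,\theta(x,y,z)\,U(x,\varphi(\Lambda^\pm)).$$
By saturation, $F^\pm\approx F_{\mathfrak p}$ on $\mathscr G$. By (4.1), $F^\pm$ belongs to $\mathcal H(\Lambda^\pm,\Lambda^\pm)$. Since $Q'$ preserves each $H_l$, it lies in the subspace $\mathcal K^\pm$ of $Q'$-invariant vectors.

For $F_1,F_2\in\mathcal K^\pm$, the function $\tau(F_1^*F_2)$ is constant by Lemma 4.8. An orthogonal family in $\mathcal K^\pm$ is thus pointwise orthogonal, and $\dim\mathcal K^\pm\le\dim M$. Moreover $\mathcal K^\pm$ is $Q$-invariant.

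By Lemma 4.4, after shrinking $\mathscr G$, the value $F^\pm(\varphi)$ is determined by the restriction of $\varphi$ to any $Q$-translate of $\Lambda^\pm$. A half-apartment bounded by $H_l$ contains such a translate, for one of the two signs. So $F_{\mathfrak p}(\varphi)\approx F_{\mathfrak p}(\psi)$ for every move inside $\mathscr G$, and Lemma 2.2 applies again. ∎

**Proposition 4.10.** *If $\varepsilon$ is small enough in terms of $d$, then $\eta=0$.*

*Proof.* Fix $\mathfrak p$, and let $f$ be given by Lemma 4.9. Precomposing $\varphi$ with the reflection in $H_l$ preserves $\mu$ and $\varphi(\mathfrak p)$, and replaces $v_i(\varphi)$ by $v_{2l-i}(\varphi)$. Hence
$$f(2l-i,2l-j,2l-k)\approx f(i,j,k).$$
Let $g(i,j)$ be the weak-$*$ limit, along a fixed non-principal ultrafilter, of the averages $\frac1{2n+1}\sum_{|k|\le n}f(i,j,2k)$. Averaging the last relation and those of Lemma 4.7(1),(2) gives
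$$g(2l-i,2l-j)\approx g(i,j),\qquad g(j,i)\approx-g(i,j),$$
$$f(i,j,k)\approx g(i,j)+g(j,k)-g(i,k).$$
If $i$ and $j$ have the same parity, taking $l=(i+j)/2$ shows that $g(i,j)\approx0$.

Shrink $\mathscr G$ so that the conclusion of Lemma 4.9 holds on it for all $i,j,k$. Let $\varphi\in\mathscr G$ and $p=\varphi(\mathfrak p)$. Measure parity in $T_p$ from $v_0(\varphi)$. For a vertex $v$ of parity $i\in\{0,1\}$, put
$$\bar g(v,v')=g\big(i,\,i+\mathrm{dist}(v,v')\big).$$

Consider three vertices $v,v',v''$ lying on a common geodesic, in any order. The lines through them form a set of positive measure. By saturation, they are therefore of the form $v_i(\psi),v_j(\psi),v_k(\psi)$, where $\psi\in\mathscr G$ is obtained from $\varphi$ by two moves along walls parallel to $H_0$. In particular $\psi(\mathfrak p)=p$, and parities are respected.

At most two reflections $n\mapsto2l-n$ take $(i,j)$ to the pair used to define $\bar g(v,v')$. So $g(i,j)\approx\bar g(v,v')$, and similarly for the other two pairs. We obtain
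$$\Theta_p(v,v',v'')\approx\bar g(v,v')+\bar g(v',v'')-\bar g(v,v'').\tag{4.2}$$

For an arbitrary triple, apply Lemma 4.7(2) with $m$ its median. The three resulting triples are aligned, and the terms of (4.2) involving $m$ cancel. So (4.2) holds for all triples. In particular $\Theta_p(v,v',v'')\approx0$ whenever the three vertices are even.

Compose $\theta$ with the elements of a countable norming set of normal functionals, and apply (2.1) in each of the three variables in turn. This gives $\theta\approx0$ almost everywhere on $(\partial T_p)^3$. As $\mathfrak p$ was arbitrary, $\eta\le K\varepsilon\eta$ with $K$ depending only on $d$. Hence $\eta=0$ as soon as $K\varepsilon<1$. ∎

### 4.4. From panels back to generic triples

**Proposition 4.11.** *If $\eta=0$, then the connection $u$ is flat.*

*Proof.* Let $\Lambda^+,\Lambda^-$ be adjacent along $\mathfrak p$. We first claim that, for almost every $\varphi$,
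$$h(\varphi(\Lambda^+),\varphi(\Lambda^-),z)=1\quad\text{for almost every }z\in\partial T_{\varphi(\mathfrak p)}.\tag{4.3}$$
Let $\mathfrak h^\pm\supset\Lambda^\pm$ be the half-apartments bounded by the wall containing $\mathfrak p$. Starting from $\varphi$, draw $\varphi_1$ according to $\mu^\varphi_{\mathfrak h^+}$, and then $\varphi_2$ according to $\mu^{\varphi_1}_{\mathfrak h^-}$. By (M3), the law of the two ends of $\varphi_2$ in $T_{\varphi(\mathfrak p)}$ is absolutely continuous with respect to $\lambda_v\otimes\lambda_v$. Since $\eta=0$, the apartment $\varphi_2$ almost surely satisfies (4.3). Both resamplings preserve $\mu$, which proves the claim.

Now let $(\alpha,\omega)$ be a generic pair of chambers, and let $p$ be a panel of $\omega$. Let $x$ be the other chamber of $A(\alpha,\omega)$ containing $p$. Then $\alpha$ and $x$ lie on the same side of the wall through $p$. For almost every chamber $z$ containing $p$, the apartment $A[x,z]$ lies in $\mathscr G$ and equals $A(\alpha,z)$.

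Let $a$ be the product of the values of $U$ along a minimal gallery from $\alpha$ to $x$. This gallery lies in both apartments, so $u(\alpha,\omega)=a\,U(x,\omega)$ and $u(\alpha,z)=a\,U(x,z)$. By (4.3),
$$u(\alpha,z)=u(\alpha,\omega)\,U(\omega,z).\tag{4.4}$$

Fix a generic $\alpha$, and a minimal gallery $\Lambda_0,\dots,\Lambda_m=-\Lambda_0$. Under $\mu$, the chamber $\varphi(\Lambda_i)$ is distributed in the class of $\nu$. Condition on the restriction of $\varphi$ to the half-apartment through $0$ that contains $\Lambda_i$ but not $\Lambda_{i+1}$. By (M3), the law of $\varphi(\Lambda_{i+1})$ is then absolutely continuous on the ends of the panel tree.

So for almost every $\varphi$, equation (4.4) holds for all the pairs $(\omega,z)=(\varphi(\Lambda_i),\varphi(\Lambda_{i+1}))$. Multiplying along the gallery and using (M2), we get $u(\alpha,\omega')=u(\alpha,\omega)u(\omega,\omega')$ for almost every triple. ∎

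## 5. Stabilities

### 5.1. Stable lattices

Choose $\varepsilon_d\le1/560$ small enough for Proposition 4.10. Propositions 4.10, 4.11 and 4.3(1) together give the following.

**Theorem 5.1.** *Let $\Gamma$ be a type-preserving lattice in a $d$-dimensional Euclidean building, and assume (H). If $\varepsilon\le\varepsilon_d$, then every $\varepsilon$-representation $\Gamma\to U(M)$ is $56\varepsilon$-close to a representation.*

*Proof of Theorem 1.* Apply Theorem 5.1 to the type-preserving subgroup of $\Gamma$. This subgroup has finite index and $56\varepsilon\le1/10$, so Theorem 4 gives the result for $\Gamma$. ∎

### 5.2. Obstructions coming from trees

In this subsection $\Gamma$ is type-preserving and $T$ is a tree factor of $X$.

**Proposition 5.2.** *If the closure of the image of $\Gamma$ in $\mathrm{Aut}(T)$ is not $2$-transitive on $\partial T$, then $\Gamma$ has a homogeneous quasimorphism that is not a homomorphism.*

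*Proof.* We use the following case of [CF10, Theorem 1.8]; see also [IPS]. Let a group act on a locally finite tree, with a hyperbolic element, with no fixed end and with no invariant line. If its closure is not transitive on pairs of distinct points of its limit set, then it has such a quasimorphism.

Let $I$ be a segment of $T$, and let $t\in Q$ be a non-trivial translation in the direction of $T$. The marked apartments whose $T$-component maps a suitable fixed segment onto $I$ form a set of positive measure. By (M1), Poincaré recurrence applies to $t$ on $\Gamma\backslash\mathscr F$. It provides $\gamma\in\Gamma$ that moves $I$ far along a line containing $I$, preserving the orientation. Such an element is hyperbolic, and its axis contains $I$.

Since $I$ is arbitrary and $T$ is thick, the limit set is $\partial T$, and no end or line is invariant. So the quoted theorem applies. ∎

The next construction exponentiates the median cocycle of Monod and Shalom [MS04].

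**Proposition 5.3.** *The group $\Gamma$ is not tracially Ulam stable.*

*Proof.* Attach a uniform random sign $\xi_e$ to each oriented geodesic $e$ of length $2$ in $T$, independently except that reversing $e$ changes the sign. The group $\Gamma$ preserves the resulting probability space $Y$. Let $M=L^\infty(Y)\rtimes\Gamma$, with canonical unitaries $\ell_\gamma$.

For $x,y\in T\cup\partial T$, let $S(x,y)$ be the formal sum of the $\xi_e$ along the geodesic from $x$ to $y$. In the sum
$$\kappa(x,y,z)=S(x,y)+S(y,z)+S(z,x),$$
all terms cancel except those centred at the median. So $\kappa$ is a function on $Y$ bounded by $3$. If $x,y,z$ are distinct ends, it is a sum of three signs and never vanishes.

Fix a vertex $o$ and $0<s\le1/300$. Write $x,x'\in\partial T$ for the projections of $\omega,\omega'\in\Omega$, and put
$$\pi(\gamma)=e^{isS(o,\gamma o)}\ell_\gamma,\qquad c(\gamma,\omega)=e^{is(S(o,\gamma x)-S(\gamma o,\gamma x))}\ell_\gamma,\qquad u(\omega,\omega')=e^{is\kappa(o,x,x')}.$$
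We have $\pi(\gamma)\pi(\gamma')\pi(\gamma\gamma')^{-1}=e^{is\kappa(o,\gamma o,\gamma\gamma'o)}$, so $\pi$ is a $3s$-representation. Also $c(\gamma,\omega)\pi(\gamma)^{-1}=e^{is\kappa(o,\gamma x,\gamma o)}$ is within $3s$ of $1$.

The cocycle identity for $c$ and the equivariance of $u$ follow by cancelling terms. So $(c,u)$ is a connection for $\pi$, with curvature $e^{is\kappa(x,x',x'')}\ne1$. By Proposition 4.3(2) and Remark 4.5, $\pi$ is not $1/10$-close to any representation, however small $s$ is. ∎

*Proof of Theorem 2.* The first assertion follows from Theorem 1 and Proposition 5.3. Theorem 5.1 gives (c)$\Rightarrow$(a), together with the estimate. By [BOT13, Corollary 3.5], a group having a homogeneous quasimorphism that is not a homomorphism is not Ulam stable, which gives (a)$\Rightarrow$(b). Finally, (b)$\Rightarrow$(c) is Proposition 5.2. ∎
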